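\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Strong spatial mixing up to the uniqueness threshold\\ for the antiferromagnetic Potts model on trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the $q$-state antiferromagnetic Potts model with edge weight $p\in[0,1]$ on trees of maximum degree $d+1$. Wu, Xu and Yang recently identified $p_c=\max\{0,1-q/(d+1)\}$ as the uniqueness threshold of the regular tree. We prove that, for every $q\ne d+1$, the same value is the threshold for strong spatial mixing, where arbitrary vertices may be pinned. The decay is exponential except at $p=p_c>0$, where it has order $n^{-1/2}$. In particular, proper colorings of trees of maximum degree $\Delta$ have strong spatial mixing exactly when $q\ge\Delta+1$, as was conjectured. For $q=d+1$ we obtain the range $p\ge1/(d+2)$, and smaller positive $p$ remain open. The proof constructs a length on the simplex that is contracted by the tree recursion.
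\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Gibbs uniqueness says that distant spins have little effect on a given vertex. Strong spatial mixing asks that this stay true after any set of nearer spins has been fixed. This paper shows that the two properties have the same threshold for the antiferromagnetic (AF) Potts model on trees, whenever the number of colors differs from the maximum degree.

Fix integers $d\ge1$, $q\ge2$ and a weight $p\in[0,1]$. Let $T$ be a finite tree of maximum degree at most $d+1$. A \emph{pinning} is a map $\xi:\Lambda\to[q]$ on a set $\Lambda$ of vertices, and the other vertices are \emph{free}. Writing $M(\sigma)$ for the number of monochromatic edges of a coloring $\sigma$, we set
\[
\mu_T^\xi[\sigma]\ \propto\ p^{M(\sigma)}\mathbf 1_{\{\sigma|_\Lambda=\xi\}},\qquad 0^0=1 .
\]
Only pinnings with positive total weight are considered. Our object of study is
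\begin{equation}\label{eq:In}
I_n:=\sup\bigl|\mu_T^\xi[\sigma_v=i]-\mu_T^{\xi'}[\sigma_v=i]\bigr| .
\end{equation}
The supremum is over all such trees $T$, vertices $v$, colors $i$, and pinnings $\xi,\xi'$ of a common set $\Lambda\not\ni v$ that agree at distance less than $n$ from $v$. \emph{Strong spatial mixing} (SSM) is the property $I_n\to0$. Uniqueness on the regular tree is the special case where $T$ is the complete $d$-ary tree of height $n$, $v$ is its root and $\Lambda$ is its set of leaves.

The uniqueness problem is now settled. Put
\[
p_c:=\max\Bigl\{0,\,1-\frac q{d+1}\Bigr\}.
\]
Following work of Jonasson~\cite{Jon}, Galanis, Goldberg and Yang~\cite{GGY}, de Boer, Buys and Regts~\cite{dBBR}, and Bencs, de Boer, Buys and Regts~\cite{BdBBR}, it was proved by Wu, Xu and Yang~\cite{WXY} that uniqueness holds exactly when $p\ge p_c$ and $(q,p)\ne(d+1,0)$. Their argument drives every marginal to the uniform distribution. It does not apply to \eqref{eq:In}, since pinned vertices can keep the marginals far from uniform at every depth.

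SSM is conjectured to hold in the same range; see~\cite{CLMM}. This is known for $q=2$~\cite{SST}. For proper colorings ($p=0$), the conjecture predicts SSM for $q\ge d+2$. Ge and \v Stefankovi\v c~\cite{GS} proved it for $q\ge1+\lceil1.764d\rceil$ and for $(q,d)=(4,2)$. Efthymiou, Galanis, Hayes, \v Stefankovi\v c and Vigoda~\cite{EGHSV} lowered the leading constant to $1.59$, and Chen, Liu, Mani and Moitra~\cite{CLMM} reached $q\ge d+4$. At positive temperature, Bencs, Berrekkal and Regts~\cite{BBR} proved SSM for
\[
p\ge1-\frac q{d+1}\Bigl(1-\frac K{d+1}\Bigr),\qquad d+1\ge\frac{e-1/2}{e-1}\,q,\qquad q\ge3,
\]
where $K>0$ is a constant. To our knowledge, these are the best previous bounds.

\subsection{Main result}

Let $\gamma:=1-(1-p)(d+1)/q$. Throughout, $C$ denotes positive constants depending only on $d,q,p$.

\begin{theorem}[Threshold for strong spatial mixing]\label{thm:main}
Let $d\ge1$, $q\ge2$ and $q\ne d+1$. Then $I_n\to0$ if and only if $p\ge p_c$. More precisely:
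\begin{enumerate}
\item[(i)] if $p>p_c$ or $q\ge d+2$, then $\gamma>0$ and $I_n\le C(1-\gamma/8)^n$;
\item[(ii)] if $q\le d$ and $p=p_c$, then $C^{-1}n^{-1/2}\le I_n\le Cn^{-1/2}$.
\end{enumerate}
For $q=d+1$, the bound in (i) holds whenever $p\ge1/(d+2)$.
\end{theorem}

For $q\ne d+1$, this extends the uniqueness theorem of~\cite{WXY} to all trees of maximum degree $d+1$ and all pinnings. The upper bounds are proved independently of~\cite{WXY}. Taking $p=0$ resolves the coloring conjecture.

\begin{corollary}[Proper colorings]\label{cor:col}
Let $\Delta,q\ge2$. Uniform proper $q$-colorings of trees of maximum degree $\Delta$ have SSM if and only if $q\ge\Delta+1$. In that case $I_n\le C\bigl(1-\frac{q-\Delta}{8q}\bigr)^n$.
\end{corollary}

Theorem~\ref{thm:main} falls short of the full conjecture for trees in one range, namely $q=d+1\ge3$ and $0<p<1/(d+2)$. There uniqueness holds by~\cite{WXY}, but we neither prove nor disprove SSM. Marginals can be nearly frozen in that range, and our estimates rely on an upper bound for them.

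\subsection{Outline of the proof}

We show that the derivative of the tree recursion contracts a weighted Euclidean length. The use of $L^2$ contraction comes from~\cite{EGHSV}. With $s_j=(1-p)x_j$ for a marginal $x$, the papers~\cite{CLMM,BBR} use expressions such as $\sum_j\dot s_j^2/(s_j(1-s_j)^2)$, multiplied by a vertex-dependent weight. This particular potential is due to Lu and Yin~\cite{LY}.

We keep that framework and change the length. Let $\ell_j=-\log(1-s_j)$, so that the recursion adds the vectors $\ell$ of the children. We use
\[
\frac1{2-(1-p)^{-1}\sum_j(\ell_j-b)}\ \sum_j\frac{\dot\ell_j^2}{\ell_j-b},
\]
minimized over a small shift $b$. The weights $\ell_j-b$ and the denominator of the prefactor are both affine in $\ell$. After the Cauchy--Schwarz inequality, the children therefore enter only through sums, however much their marginals differ. The shift does not alter the recursion, and it makes the estimate exact at the uniform distribution when $p=p_c$.

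Section~\ref{sec:rec} reduces contraction to one inequality for each color and one inequality for a sum over colors. Section~\ref{sec:scalar} proves the required one-variable estimates, and Section~\ref{sec:sum} bounds the sum. Section~\ref{sec:ssm} deduces Theorem~\ref{thm:main}. All decimal constants are values of explicit elementary expressions, rounded in the safe direction.

\section{The tree recursion and a weighted length}\label{sec:rec}

The case $p=1$ is trivial, so let $p<1$. Put
\[
a:=1-p,\qquad D:=\frac qa-1,\qquad \av f:=\frac1a\sum_{j=1}^qf_j .
\]
Then $\av1=D+1$ and $\gamma=(D-d)/(D+1)$. Through Section~\ref{sec:sum} we work in one of two regimes, using the first if both apply:
\[
\text{(I)}\quad D\ge d+1,\qquad\qquad\text{(II)}\quad 3\le q\le d\le D .
\]
For $q\ge3$, they cover all the upper bounds in Theorem~\ref{thm:main}. In regime (II),
\begin{equation}\label{eq:pD}
p(D+1)=D+1-q\ge1 .
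\end{equation}

\subsection{The one-step iteration}

For a probability vector $x$ on $[q]$, write $s_j=ax_j$ and $\ell_j=\ell(s_j)$, where $\ell(s):=-\log(1-s)$. Thus $\av s=1$.

Consider a free vertex with $k$ free children, and with $m_j$ children pinned to color $j$, where $k+\sum_jm_j\le d$. Let $x^{(1)},\dots,x^{(k)}$ be the marginals of the free children in their own subtrees. Summing over those subtrees gives the marginal $x$ of the vertex in its own subtree:
\begin{equation}\label{eq:rec}
s_j=\frac{W_j}{\av W},\qquad W_j:=p^{m_j}\prod_{u=1}^k\bigl(1-s_j^{(u)}\bigr).
\end{equation}

\begin{lemma}[A bound on the marginals]\label{lem:apriori}
For arbitrary probability vectors $x^{(u)}$, the following hold. In regime (I), $\av W\ge2$ and $s_j\le1/2$. In regime (II), $s_j\le(d+1)/(2d+1)\le4/7$.
\end{lemma}

\begin{proof}
We have $1\ge W_j\ge1-am_j-\sum_us_j^{(u)}$, so $\av W\ge D+1-d$. This proves the first claim.

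In regime (II), the sum $\sum_{j\ne i}W_j$ is affine in each $x^{(u)}$. It is therefore smallest when every child is pinned. Bernoulli's inequality gives $p^m\ge p(1-a(m-1))$ for all integers $m\ge0$. Since $ad\le q-a$, we get
\[
\sum_{j\ne i}W_j\ge p\bigl((q-1)(1+a)-ad\bigr)\ge p(qa-1).
\]
Hence $s_i\le a/(1+p(qa-1))=1/(1+pq)$. Finally, $pq\ge q(d+1-q)/(d+1)\ge d/(d+1)$.
\end{proof}

\subsection{Reduction to two inequalities}

Let $\Omega$ be the convex set of probability vectors with $\max_js_j\le4/7$. On $\Omega$ we have $\av\ell\le\frac74\ell(4/7)<3/2$. Let $\dot x$ be a tangent vector at $x\in\Omega$ that vanishes outside the support of $x$. With $\dot\ell_j=a\dot x_j/(1-s_j)$, define
\begin{equation}\label{eq:norm}
\|\dot x\|_x^2:=\min_{0\le b\le\frac13\min_js_j}\ \frac1{2-\av{\ell-b}}\sum_j\frac{\dot\ell_j^2}{\ell_j-b}.
\end{equation}
Terms of the form $0/0$ are omitted, here and below. We will not need the triangle inequality for $\|\cdot\|_x$. Writing $|\cdot|$ for the Euclidean norm, we have
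\begin{equation}\label{eq:compare}
\frac{a^2}2|\dot x|^2\le\|\dot x\|_x^2\le2\sum_j\frac{\dot\ell_j^2}{\ell_j}.
\end{equation}

Now take $k\ge1$, points $x^{(u)}\in\Omega$ and tangent vectors $\dot x^{(u)}$. Let $\dot x$ be the resulting derivative of \eqref{eq:rec}. Let $b_u$ attain the minimum in \eqref{eq:norm} for child $u$, and put
\[
L_j:=\sum_u\bigl(\ell_j^{(u)}-b_u\bigr)\ge0,\qquad
\Psi:=\sum_u\bigl(2-\av{\ell^{(u)}-b_u}\bigr)=2k-\av L>0 .
\]
The shifts cancel in the normalization, so
\begin{equation}\label{eq:zeta}
s_j=\zeta p^{m_j}e^{-L_j},\qquad\text{where}\quad \av W\le\zeta^{-1}\le D+1 .
\end{equation}

\begin{lemma}[Sufficient condition for contraction]\label{lem:suff}
Let $A,\theta>0$, $\eta\ge0$ and $0\le b\le\frac13\min_js_j$. Suppose that
\begin{align}
\frac{A^2}\theta\,\frac{s_j}{(1-s_j)^2(\ell_j-b)}+s_j\log\frac\zeta{s_j}&\le2A\qquad\text{whenever }s_j>0,\label{eq:cond1}\\
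\theta\Psi+\av{\ell-b}&\le2-\eta .\label{eq:cond2}
\end{align}
Then $\|\dot x\|_x^2\le(1-\eta/2)\max_u\|\dot x^{(u)}\|_{x^{(u)}}^2$.
\end{lemma}

\begin{proof}
Call the maximum $\rho^2$. Put $f_j=-\sum_u\dot\ell_j^{(u)}$ and $g_j=f_j-\sum_ix_if_i$. Differentiating \eqref{eq:rec} gives $\dot\ell_j=s_jg_j/(1-s_j)$. By the Cauchy--Schwarz inequality,
\[
\sum_j\frac{f_j^2}{L_j}\le\sum_u\sum_j\frac{(\dot\ell_j^{(u)})^2}{\ell_j^{(u)}-b_u}\le\Psi\rho^2 .
\]
Completing a square gives $f_j^2/L_j\ge2f_js_jg_j/A-L_js_j^2g_j^2/A^2$. Moreover, $\sum_js_jf_jg_j=\sum_js_jg_j^2$. Thus
\[
\sum_j\frac{2A-s_jL_j}{A^2}\,s_jg_j^2\le\Psi\rho^2 .
\]
By \eqref{eq:zeta}, $L_j\le\log(\zeta/s_j)$ when $s_j>0$. So \eqref{eq:cond1} yields $\sum_j\dot\ell_j^2/(\ell_j-b)\le\theta\Psi\rho^2$. Divide by $2-\av{\ell-b}\in(0,2]$ and apply \eqref{eq:cond2}.
\end{proof}

\section{The scalar inequalities}\label{sec:scalar}

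For $0<h\le1/4$, put
\[
\tau:=\frac h{1-h},\qquad A_h:=h(1-h),\qquad\zeta_h:=he^{1-h},\qquad c:=\ell(h)-h .
\]
These values are chosen so that, with $(A,\theta,b,\zeta)=(A_h,\tau,c,\zeta_h)$, the two sides of \eqref{eq:cond1} are tangent at $s_j=h$. Note that $h^2/2\le c\le\tau h/2$ and $\zeta_h\le(3+4h)/7$. At $h=1/4$ we have $\tau=1/3$, $A_h=3/16$, $\zeta_h=0.52925\ldots$ and $c=0.03768\ldots$.

\subsection{The inequality for one color}

Define
\[
R(s):=2A_h-s\log\frac{\zeta_h}s-\frac{A_h^2}\tau\,\frac s{(1-s)^2\max\{\ell(s)-c,\,2s/3\}} .
\]

\begin{lemma}\label{lem:R}
We have $R(s)\ge0$ for $0<s\le(3+4h)/7$. If $h=1/4$ and $0\le\eps\le3/5$, then $R((1+\eps)/4)\ge3\eps^2/80$.
\end{lemma}

\begin{proof}
Write $s=h(1+\eps)$ and $z=\tau\eps\le3/7$. Then $1-s=(1-h)(1-z)$ and $\ell(s)-c=h-\log(1-z)$. The standard bound $(1+\eps)\log(1+\eps)-\eps\ge3\eps^2/(6+2\eps)$ gives
\begin{equation}\label{eq:RV}
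\frac{R(s)}{A_h}\ge V-\frac s{(1-z)^2\max\{\ell(s)-c,\,2s/3\}},\qquad V:=1+z+\frac{3\eps(\eps+z)}{2(3+\eps)} .
\end{equation}

\emph{The case $\eps\ge0$.} Since $-\log(1-z)\ge2z/(2-z)$, we have $(\ell(s)-c)/h\ge(2+2\eps+z)/(2-z)$. It therefore suffices to show that
\[
V\Bigl(2+\frac z{1+\eps}\Bigr)\ge\frac{2-z}{(1-z)^2}.
\]
Fix $z$ and let $\eps\ge3z$ vary. Then
\[
\partial_\eps\log V\ge\frac{3\eps}{2(1+z)(3+\eps)+3\eps(\eps+z)}\ge\frac\eps{2(1+\eps)^2},
\]
while the logarithmic derivative of the second factor is at least $-z/(2(1+\eps)^2)$. So the product increases with $\eps$, and we may take $\eps=3z$. At this value,
\[
V-\frac{(2-z)(1+3z)}{(1-z)^2(2+7z)}=\frac{z^2(3-7z)(2+7z-7z^2)}{(1+z)(1-z)^2(2+7z)}\ge0 .
\]
If $h=1/4$, then $\eps=3z$, so this expression is a lower bound for $R(s)/A_h$. For $z\le1/5$ we have $3-7z\ge2(1+z)(1-z)^2$ and $2+7z-7z^2\ge0.9(2+7z)$. The expression is then at least $1.8z^2=\eps^2/5$, which proves the second claim.

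\emph{The case $\eps<0$.} Put $t=-\eps\in(0,1)$ and $w=\tau t\le t/3$. From $\log(1+w)\le w-w^2/(2+2w)$ we obtain $\ell(s)-c\ge s(1-r)$, where $r:=w(2-t)/(2-2t)$. By \eqref{eq:RV}, it suffices to prove
\[
X\max\{1-r,\,2/3\}\ge1,\qquad X:=(1+w)^2\Bigl(1-w+\frac{3t(t+w)}{2(3-t)}\Bigr).
\]
Fix $t$. While $r<1$, the function $X(1-r)$ is a product of positive affine functions of $w$, so it is log-concave. It is at least $1$ at $w=0$.

If $t\le3/5$, it remains to check $w=t/3\le1/5$. There $r<1$ and
\[
X(1-r)-1=\frac{w^2\bigl[(4+12w+7w^2)(2-8w+3w^2)-3\bigr]}{2(1-w)(1-3w)} .
\]
The bracket is at least $5-8w-84w^2>0$.

If $t>3/5$, then $r=1/3$ at a point $w_*\ge w_0:=\frac{10}{21}(1-t)$. Since $X$ increases for $w\in[0,1/3]$, it suffices to show that $X\ge3/2$ at $w_0$. Indeed, this handles $w\ge w_*$ directly and $w\le w_*$ by log-concavity. We have $3t/(6-2t)\ge3/8$, and the tangent at $t=3/5$ gives $3t^2/(6-2t)\ge\frac9{16}-\frac{27}{32}(1-t)$. Hence, at $w_0$,
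\[
X\ge(1+w_0)^2\Bigl(\frac{25}{16}-\frac{12}5w_0\Bigr).
\]
The right side is log-concave in $w_0\in[0,4/21]$ and exceeds $1.56$ at both endpoints.
\end{proof}

\subsection{The functions governing the sum}

For $0<s\le4/7$, define
\[
S(s):=\frac{2s}{1-h}-\bigl(\ell(s)-c\bigr)-\tau\Bigl(2-\log\frac{\zeta_h}s\Bigr),\qquad P(s):=S(s)+\frac\tau2s-c .
\]
We have $S(h)=0$ and
\begin{equation}\label{eq:Sprime}
S'(s)=\frac{(s-h)\,\omega(s)}{1-h},\qquad\omega(s):=\frac1s-\frac1{1-s}.
\end{equation}

\begin{lemma}\label{lem:SP}
For $0<s\le4/7$, we have $S(s)\ge(s-h)^2/25$ and $P(s)\ge0$. If $h=1/4$, then also
\begin{align}
S\bigl((1+\eps)/4\bigr)&\ge0.056\min\{\eps,3/5\}^2 &&(0\le\eps\le9/7),\label{eq:Sup}\\
S(s)-(3c-s)_+&\ge\tfrac{16}9(1/4-s)^2 &&(0<s\le1/4).\label{eq:Sdown}
\end{align}
\end{lemma}

\begin{proof}
Since $\omega$ decreases, so does $S(s)/(s-h)^2$. In particular,
\begin{equation}\label{eq:Squad}
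S(s)\ge\frac{1-2h}{2h(1-h)^2}(h-s)^2\qquad(s\le h),
\end{equation}
and $S(s)\ge\frac12\omega(2/5)(s-h)^2$ for $h\le s\le2/5$.

On $[2/5,4/7]$, the function $S$ first increases and then decreases. For $h=1/4$, both endpoint values exceed $0.02018$. Together with the monotonicity of $S(s)/(s-h)^2$, this gives \eqref{eq:Sup}. On the same interval, \eqref{eq:Sprime} shows that $(1-h)S(s)$ decreases in $h$. So $S(s)>0.015$ there for every $h$, which completes the first claim.

For $s\ge h$, the inequality $P(s)\ge0$ follows from $c\le\tau h/2$. For $s<h$, minimizing the quadratic given by \eqref{eq:Squad} yields
\[
P(s)\ge\frac{\tau h}2-c-\frac{h^3}{8(1-2h)}\ge h^3\Bigl(\frac16+\frac h4+\frac{3h^2}{10}+\frac{h^3}3-\frac1{8(1-2h)}\Bigr).
\]
The product of $1-2h$ with the sum of the first four terms decreases in $h$. It exceeds $0.126$ at $h=1/4$, so the bracket is positive.

For \eqref{eq:Sdown}, let $H(s)=S(s)-\frac{16}9(1/4-s)^2$, which is nonnegative by \eqref{eq:Squad}. We have $H(3c)>0.03$, and $-H'(s)=\frac43(\frac14-s)(\omega(s)-\frac83)>0.9$ for $s\le3c$. Hence $H(s)\ge0.03+0.9(3c-s)\ge3c-s$ for such $s$.
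\end{proof}

\section{The constrained sum and contraction}\label{sec:sum}

\subsection{Choice of the parameters}

We return to the setting of Lemma~\ref{lem:suff}. Write $\zeta=\zeta_he^\delta$, where either $\delta=0$ and $h\le1/4$, or $\delta>0$ and $h=1/4$. In both cases $s_j\le(3+4h)/7$, and \eqref{eq:zeta} gives
\begin{equation}\label{eq:taulow}
\tau\ge\frac1{e(D+1)} .
\end{equation}
In regime (I) we have $\zeta\le1/2$, so $\delta=0$. Choose
\[
b:=0\quad\text{in regime (I)},\qquad b:=\min\bigl\{c,\tfrac13\min_js_j\bigr\}\quad\text{in regime (II)} .
\]
Then $\ell_j-b\ge\max\{\ell_j-c,2s_j/3\}$.

We take $A=A_h(1+y)$ and $\theta=\tau(1+y)^2$, so that $A^2/\theta=A_h^2/\tau$. When $\delta=0$, set $y=0$; then \eqref{eq:cond1} holds by Lemma~\ref{lem:R}. When $\delta>0$, it holds for any $y\ge0$ such that
\begin{equation}\label{eq:y}
s_j\delta-R(s_j)\le\tfrac38y\qquad(j\in[q]).
\end{equation}
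With $\bar s:=\max_js_j$, the value $y=\frac83\bar s\delta$ is always allowed.

To treat \eqref{eq:cond2}, put $\chi_j:=2(1-am_j)-L_j$. Since $k\le d-\sum_jm_j$,
\begin{equation}\label{eq:Psichi}
\Psi\le\av\chi-2(D+1-d).
\end{equation}
Define
\[
S_j:=\frac{2s_j}{1-h}-(\ell_j-c)-\tau\chi_j,\qquad P_j:=S_j+\frac\tau2s_j-c,
\]
and
\begin{equation}\label{eq:G}
G:=\frac1a\sum_jS_j-(D+1)(c-b)=\frac1a\sum_jP_j+(D+1)b-\frac\tau2 .
\end{equation}
Using $\av s=1$, $2/(1-h)=2+2\tau$ and \eqref{eq:Psichi}, we obtain
\begin{equation}\label{eq:master}
\theta\Psi+\av{\ell-b}\le2-2\tau(D-d)-(G-N),\qquad N:=(2y+y^2)\tau\Psi .
\end{equation}
The rest of this section bounds $G-N$ from below.

\subsection{The contribution of a single color}

Call $j$ \emph{light} if $p<5/24$ and $m_j\ge1$, and \emph{regular} otherwise. We have $2a+\log p\ge0$ for $p\ge5/24$. So \eqref{eq:zeta} shows that every regular color satisfies
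\begin{equation}\label{eq:regular}
\chi_j\le2-\log\frac\zeta{s_j},\qquad S_j\ge S(s_j)+\tau\delta,\qquad P_j\ge P(s_j)+\tau\delta .
\end{equation}
Put $\delta':=\min\{\delta,2/5\}$ and $\beta:=8\delta'/(5(D+1))$.

\begin{lemma}\label{lem:color}
Suppose that $\delta=0$ or $D\ge4$. Then $\beta\le\tau\delta'$, and $P_j\ge\beta$ for every color. In regime (II), every color with $s_j<3c$ satisfies
\begin{equation}\label{eq:tiny}
P_j+\frac{D+1}3s_j\ge\beta+0.529\,\tau .
\end{equation}
\end{lemma}

\begin{proof}
If $\delta>0$, we are in regime (II) with $\tau=1/3$. Then $D\ge4$ and \eqref{eq:pD} give
\[
\beta\le\tau\delta',\qquad\beta\le4.8\,\tau p\delta' .
\]
Both bounds are trivial for $\delta=0$.

Write $P_j=\phi(s_j)-\tau\chi_j$, where $\phi(s):=(2+\frac52\tau)s-\ell(s)\ge0$. For $s\le h$ we have $\ell(s)\le(1+\tau/2)s$, and hence
\begin{equation}\label{eq:phi}
\phi(s)\ge\tau(1+h)s/h .
\end{equation}

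\emph{Regular colors.} Here $P_j\ge\beta$ by \eqref{eq:regular}. Suppose $s_j<3c$ and $D\ge3$, and put $r=s_j/h<1$. Then $(D+1)s_j/3\ge\tau r$. By \eqref{eq:regular} and \eqref{eq:phi}, the left side of \eqref{eq:tiny} is at least
\[
\tau\bigl((2+h)r-1-h-\log r+\delta\bigr)\ge\tau\bigl(\log(2+h)-h+\delta\bigr)\ge\tau(0.56+\delta).
\]

\emph{Light colors with $m_j\ge2$.} Here $\chi_j\le2(2p-1)\le-7/6$. So $P_j\ge7\tau/6\ge\beta+0.529\tau$.

\emph{Light colors with $m_j=1$.} Put $v=\delta'-L_j\le2/5$ and $s'=hpe^{1-h+v}$. Then $s'\le h$ and $s'\le s_j$, with $s'=s_j$ if $\delta=0$. For $h=1/4$, the function $\phi$ increases on $[0,4/7]$. Since $(1+h)e^{1-h}\ge2.64$, \eqref{eq:phi} gives
\[
P_j\ge\tau\bigl(2.64\,pe^v-2p+L_j\bigr).
\]
For $v\le2/5$ we have $2.64e^v\ge2+4.8v$. As $4.8p\le1$, it follows that $P_j\ge4.8\tau p(v+L_j)\ge\beta$.

In regime (II), \eqref{eq:pD} also gives
\[
\frac{D+1}3s_j\ge\frac{s'}{3p}=\frac{(1-h)e^{1-h}}3\,\tau e^v\ge0.529\,\tau e^v .
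\]
This proves \eqref{eq:tiny} if $v\ge0$. If $v<0$, we use $e^v\ge1+v$ and $0.529+2p<1$. The left side of \eqref{eq:tiny} is then at least
\[
\tau\bigl((0.529+2p)e^v-2p+\delta'-v\bigr)\ge\tau(0.529+\delta').\qedhere
\]
\end{proof}

\subsection{Lower bounds for the sum}

Let $\pi$ denote the uniform probability vector.

\begin{lemma}[The case $\delta=0$]\label{lem:zero}
Let $\delta=0$, so that $N=0$. In regime (I), $G\ge-\tau/2$. In regime (II),
\[
G\ge\min\bigl\{0.029\,\tau,\ a^2|x-\pi|^2/25\bigr\}.
\]
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:G} and $P_j\ge0$. Consider regime (II). If $b<c$, apply \eqref{eq:tiny} to the smallest coordinate to get $G\ge0.029\tau$.

If $b=c$, then $G=a^{-1}\sum_jS_j$. A regular color has $S_j\ge(s_j-h)^2/25$ by Lemma~\ref{lem:SP}. A light color has $s_j\le\frac5{24}eh<0.57h$, so
\[
S_j\ge c-\frac\tau2s_j\ge0.12h^2\ge(s_j-h)^2/25 .
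\]
Finally, $\sum_j(s_j-h)^2\ge a^2|x-\pi|^2$.
\end{proof}

\begin{lemma}[The case $\delta>0$, $d\ge4$]\label{lem:large}
Let $\delta>0$ and $d\ge4$. With $y=\frac83\bar s\delta$, we have $G-N\ge0.002$.
\end{lemma}

\begin{proof}
Here $h=1/4$, and $\bar s\le5/9$ by Lemma~\ref{lem:apriori}.

\emph{Step 1. Bounds on $\Psi$ and $G$.} Every color satisfies $\chi_j\le es_j/\zeta$. For regular colors this follows from \eqref{eq:regular}. For light colors with $m_j=1$, it follows from $2p-L_j\le ep(1-L_j)\le epe^{-L_j}$. For the other light colors, $\chi_j<0$. Thus \eqref{eq:Psichi} gives
\begin{equation}\label{eq:Psi1}
0<\Psi\le\frac e\zeta-2=4e^{1/4-\delta}-2 .
\end{equation}
In particular, $\zeta<e/2$ and $\delta<1$. Light colors therefore have $s_j<5e/48<2/7$.

If $\bar s>2/7$, the largest coordinate is regular. Using \eqref{eq:regular} for that color, together with $1/a\ge1$, improves \eqref{eq:Psi1} to
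\begin{equation}\label{eq:Psi2}
\Psi\le Ke^{-\delta}-\lambda-\delta,\qquad K:=4e^{1/4}(1-\bar s),\qquad\lambda:=\log(\zeta_{1/4}/\bar s).
\end{equation}

Next we apply Lemma~\ref{lem:color} in \eqref{eq:G}. If $b=c$, we use $(D+1)c-1/6>0.02$. If $b<c$, we use \eqref{eq:tiny} for the smallest coordinate. For the largest coordinate we use \eqref{eq:regular} when $\bar s>2/7$. In all cases,
\begin{equation}\label{eq:Glow}
G\ge1.6\,\delta'+0.0096+P(\bar s)\mathbf 1_{\{\bar s>2/7\}} .
\end{equation}

\emph{Step 2. The range $\bar s\le2/7$.} For every $\bar s\le5/9$ we have $y\le3\delta/2$, so
\[
N\le\tfrac{16}9\bar s\,\delta\bigl(1+\tfrac34\delta\bigr)\Psi .
\]
Also, $(1+\frac34\delta)e^{-\delta}\le1-\delta/4$ on $[0,1]$. If $\bar s\le2/7$, then \eqref{eq:Psi1} gives $N\le1.6\,\delta(1-0.88\delta)\le1.6\,\delta'$, and \eqref{eq:Glow} finishes the proof.

\emph{Step 3. The range $2/7<\bar s\le5/9$.} By \eqref{eq:Psi2},
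\[
\bigl(1+\tfrac34\delta\bigr)\Psi\le K-\lambda-\bigl(1+\tfrac14K+\tfrac34\lambda\bigr)\delta-\tfrac34\delta^2 .
\]
On this range, both $K-\lambda$ and $1+1.4\lambda-0.4K$ decrease in $\bar s$. Their endpoint values give $0<K-\lambda<3.06$ and $1+1.4\lambda>0.4K$. Hence
\[
N\le B\delta(1-0.65\,\delta-0.245\,\delta^2),\qquad B:=\tfrac{16}9\bar s(K-\lambda).
\]
The cubic multiplying $B$ is less than $0.314$ for $\delta\ge0$. Treating $\delta\le2/5$ and $\delta>2/5$ separately, we get
\[
N-1.6\,\delta'\le Q(B):=\max\Bigl\{\frac{(B-1.6)_+^2}{2.6B},\ 0.314B-0.64\Bigr\}.
\]
The function $Q$ is nondecreasing, and $B$ increases with $\bar s$. The derivative $P'(s)=\frac{17}6-\frac1{1-s}-\frac1{3s}$ is concave and positive at $2/7$. So the minimum of $P$ on any subinterval is attained at an endpoint. Evaluating at the endpoints gives:
\[
\begin{array}{c|ccccc}
\bar s&[2/7,0.35]&[0.35,0.4]&[0.4,0.45]&[0.45,0.5]&[0.5,5/9]\\\hline
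B\le&1.83&2.00&2.14&2.24&2.303\\
Q(B)\le&0.012&0.031&0.053&0.071&0.0832\\
P(\bar s)\ge&0.011&0.032&0.049&0.064&0.0758
\end{array}
\]
In every column, $P(\bar s)+0.0096-Q(B)\ge0.002$. Now apply \eqref{eq:Glow}.
\end{proof}

When $q=d=3$, the uniform vector at $p_c$ has $s_j=1/4$ and $\delta=0$. A constant lower bound is then unavailable for $\delta>0$, and we need a quadratic one.

\begin{lemma}[The case $\delta>0$, $q=d=3$]\label{lem:three}
Let $\delta>0$ and $q=d=3$, and put $\eps=(4\bar s-1)_+\le9/7$. Some $y$ satisfying \eqref{eq:y} gives $G-N\ge0.001\,\eps^2$.
\end{lemma}

\begin{proof}
Here $p\ge1/4$, so all colors are regular. Also $\sum_js_j=a\le3/4$. Put $Y=2\delta/3$. Since $D+1=3/a$, equations \eqref{eq:G} and \eqref{eq:regular} give
\[
G\ge\frac1a\Bigl(\delta+\sum_jS(s_j)-(3c-\min_js_j)_+\Bigr).
\]
The two smaller coordinates satisfy $\sum(1/4-s_j)_+^2\ge\eps^2/32$. By \eqref{eq:Sup} and \eqref{eq:Sdown},
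\begin{equation}\label{eq:G3}
G\ge2Y+\frac43\Bigl(0.056\min\{\eps,3/5\}^2+\frac{\eps^2}{18}\Bigr)\ge2Y+0.148\min\{\eps,3/5\}^2 .
\end{equation}
Next, \eqref{eq:Psichi} and \eqref{eq:regular} give $\Psi\le6-\frac43\sum_j\log(\zeta/s_j)$. We have $64s_1s_2s_3\le(1+\eps)(1-\eps/2)^2$ and $\log(4\zeta)=\frac34+\delta$. Thus
\[
0<\frac\Psi3\le\kappa-2Y,\qquad\kappa:=1+\frac49\log\bigl((1+\eps)(1-\eps/2)^2\bigr)\le1 .
\]

Suppose first that $\eps\le3/5$. By Lemma~\ref{lem:R}, we may take
\[
y=\max_{0\le t\le\eps}\bigl\{(1+t)Y-t^2/10\bigr\}>0 .
\]
Let $t$ attain this maximum. Then $(1+y)^2\le(1+(1+t)Y)^2-t^2/5$, and so
\begin{align*}
N-2Y&\le(1+y)^2(1-2Y)-1\\
&\le2t(1+t/5)Y-(1+t)(3-t)Y^2-t^2/5\\
&\le t^2\Bigl(\frac{(1+t/5)^2}{(1+t)(3-t)}-\frac15\Bigr)\le\frac2{15}\eps^2 .
\end{align*}
The last step uses $3(1+t/5)^2\le(1+t)(3-t)$ for $t\le3/5$. Comparing with \eqref{eq:G3} proves the claim.

If $\eps>3/5$, take $y=(1+\eps)Y$. The function $\kappa$ is concave in $\eps$, and its tangent at $3/4$ gives $\kappa\le1.631-\frac{16}{35}(1+\eps)$. Hence $(1+\eps)\kappa\le1.455$, and
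\[
N-2Y\le\frac{(2y+y^2)(1.455-2y)-2y}{1+\eps}\le\frac{0.455^2}{1.6\cdot2.545}<0.051 .
\]
Since \eqref{eq:G3} gives $G-2Y>0.053$, we get $G-N>0.002>0.001\eps^2$.
\end{proof}

\subsection{Contraction}

\begin{theorem}[One-step contraction]\label{thm:contract}
In regimes (I) and (II), the recursion \eqref{eq:rec} with $x^{(u)}\in\Omega$ satisfies
\[
\|\dot x\|_x\le(1-\gamma/8)\max_u\|\dot x^{(u)}\|_{x^{(u)}} .
\]
If $D=d$, the factor can be replaced by $1-\eta_0|x-\pi|^2$, where $\eta_0=\eta_0(d,q)>0$.
\end{theorem}

\begin{proof}
By \eqref{eq:master} and Lemmas~\ref{lem:zero}--\ref{lem:three}, condition \eqref{eq:cond2} holds with $\eta=\frac32\tau(D-d)$ in both regimes. By \eqref{eq:taulow}, $\eta/2\ge3\gamma/(4e)\ge\gamma/4$. Apply Lemma~\ref{lem:suff} and take square roots.

If $D=d$, the same lemmas give $G-N\ge C^{-1}|x-\pi|^2$. In the case of Lemma~\ref{lem:three}, this uses $\sum_js_j=3/4$, which implies $|x-\pi|\le C\eps$. Lemma~\ref{lem:suff} then gives the second claim.
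\end{proof}

\section{From contraction to strong spatial mixing}\label{sec:ssm}

Fix $T,v,\xi,\xi'$ as in \eqref{eq:In}, with $n\ge4$. Root $T$ at $v$ and delete the descendants of pinned vertices, which does not change the marginal at $v$. For a free vertex $u\ne v$, let $x^{(u)}$ and $\tilde x^{(u)}$ be its subtree marginals under $\xi$ and $\xi'$.

The root has at most $d+1$ children. Its normalization $\sum_jW_j$ is at least $p^{d+1}$ if $p>0$, and at least $q-d-1\ge1$ if $p=0$ and $q\ge d+2$. Its marginal is thus a Lipschitz function of those of its children. It suffices to bound $|x^{(u)}-\tilde x^{(u)}|$ at depth $1$.

\subsection{Exponential decay}\label{sub:exp}

Assume regime (I) or (II), with $D>d$. Let $u$ be a free vertex at depth $n-2$. By Lemma~\ref{lem:apriori}, both of its marginals lie in $\Omega$. If $p>0$, all their coordinates are at least $p^d/q$. If $p=0$, both vanish on the colors of the pinned children of $u$. Their other coordinates are at least $(3/7)^d/q$, because the free children of $u$ also have marginals in $\Omega$.

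For each such $u$, join $x^{(u)}$ to $\tilde x^{(u)}$ by a segment parametrized by $[0,1]$. By \eqref{eq:compare}, its speed in the length \eqref{eq:norm} is at most $C$. Propagate these paths towards the root by \eqref{eq:rec}. The resulting paths stay in $\Omega$, have constant support, and join the two marginals at each vertex.

By Theorem~\ref{thm:contract}, the speeds at depth $1$ are at most $C(1-\gamma/8)^{n-3}$. Integrating and using \eqref{eq:compare}, we obtain $I_n\le C(1-\gamma/8)^n$.

\subsection{The critical parameter}\label{sub:crit}

Assume regime (II) with $D=d$. The set
\[
\Omega_0:=\{x\in\Omega:\ \min_jx_j\ge p^d/q\}
\]
is compact and convex. It contains $\pi$ and every value of \eqref{eq:rec}. On $\Omega_0$, the length \eqref{eq:norm} is continuous and satisfies $C_0^{-1}|\dot x|\le\|\dot x\|_x\le C_0|\dot x|$ for a constant $C_0$.

Let $\operatorname{dist}(x,\tilde x)$ be the infimum of $\int\|\dot x\|$ over Lipschitz paths from $x$ to $\tilde x$ in $\Omega_0$. Let $\rho_m$ be the largest value of $\operatorname{dist}(x^{(u)},\tilde x^{(u)})$ over free vertices at depth $n-1-m$, or $0$ if there are none. These numbers are bounded by the diameter of $\Omega_0$.

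Take $\rho>\rho_m$ and a free vertex at depth $n-2-m\ge1$. Join the two marginals of each free child by a path on $[0,1]$ with speed at most $\rho$ almost everywhere. By Theorem~\ref{thm:contract}, the induced path $x(t)$ has speed at most $\rho(1-\eta_0|x(t)-\pi|^2)$.

Consider the times at which $|x(t)-\pi|\le\rho/(8C_0)$. If two of them differ by at least $1/2$, replace the path between them by a segment. The new path has length at most $\rho/2+\rho/4$. Otherwise these times have measure at most $1/2$, and the path has length at most $\rho-\eta_0\rho^3/(128C_0^2)$. Letting $\rho\downarrow\rho_m$, we find a constant $\eta_1=\eta_1(d,q)>0$ such that
\begin{equation}\label{eq:cubic}
\rho_{m+1}\le\rho_m-\eta_1\rho_m^3 .
\end{equation}
Thus $\rho_{m+1}^{-2}\ge\rho_m^{-2}+2\eta_1$ as long as these numbers are nonzero. This gives $I_n\le Cn^{-1/2}$.

\subsection{Two colors}\label{sub:ising}

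For completeness, we include the classical argument for $q=2$, $p>0$ and $D\ge d$. A child with log-odds $z\in[-\infty,\infty]$ contributes $-\varphi(z)$ to the log-odds of its parent, where
\[
\varphi(z)=2\operatorname{artanh}\bigl(D^{-1}\tanh(z/2)\bigr).
\]
This function is bounded, and its derivative is even and decreasing on $[0,\infty)$. Hence $|\varphi(z)-\varphi(z')|\le2\varphi(|z-z'|/2)$.

Let $\rho_m$ now be the largest difference of log-odds at depth $n-1-m$. Then $\rho_0\le C$ and
\[
\rho_{m+1}\le2d\,\varphi(\rho_m/2)\le(d/D)\rho_m\le(1-\gamma)\rho_m .
\]
If $D=d\ge2$, then $\varphi'''(0)<0$, so the first inequality gives \eqref{eq:cubic}.

\subsection{Lower bounds and the complementary range}

We use two results about the complete $d$-ary tree of height $n$. Let $J_n$ be the largest value of $|\mu^\xi[\sigma_{\rm root}=1]-1/q|$ over pinnings $\xi$ of its leaves.
\begin{itemize}
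\item If $p<p_c$ or $(q,p)=(d+1,0)$, then $J_n\not\to0$. Also $J_n\not\to0$ if $p=0$ and $q\le d$, since then $p<p_c$. This is the nonuniqueness part of \cite[Theorem~1.1]{WXY}, which collects earlier results.
\item If $2\le q\le d$ and $p=p_c$, then $\sqrt n\,J_n$ has a positive finite limit. This is \cite[Corollary~1.2]{WXY}, based on the work of Gu, Wu and Yang~\cite{GWY}.
\end{itemize}
Averaging the root marginal over all color permutations of a pinning gives $1/q$. Therefore $I_n\ge J_n$.

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:col}]
Let $p<1$. If $q\ge d+2$, or if $q=d+1$ and $p\ge1/(d+2)$, then $D\ge d+1$. If $q\le d$, then $p>p_c$ means $D>d$, and $p=p_c$ means $D=d$. The upper bounds therefore follow from Sections~\ref{sub:exp}--\ref{sub:ising}.

Since $I_n\ge J_n$ and $I_n$ is nonincreasing, the two quoted results give the failure of SSM and the lower bound in (ii). For the corollary, take $p=0$ and $d=\Delta-1$, so that $\gamma=(q-\Delta)/q$.
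\end{proof}

\end{document}
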